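\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title{Tracy--Widom fluctuations for Wigner matrices with interacting entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

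\begin{document}
\maketitle

\begin{abstract}
We prove the Tracy--Widom law for $N\times N$ real symmetric matrices whose bounded entries, possibly discrete and non-symmetrically distributed, are coupled by a weak analytic interaction. The coupling constant does not depend on $N$, so the interaction may be of order $N^2$. We assume neither decay of correlations nor orthogonal invariance, and the density of states need not be determined by the covariance of the entries. Examples include Ising and $p$-spin couplings with arbitrary geometry, and random graphs weighted by a function of their spectrum. The main step shows that such a Gibbs measure is, up to a negligible error, a log-concave mixture of product measures.
\end{abstract}

\section{Model}

Fix $K\geq1$ and put $n=N(N+1)/2$. We identify a vector $x=(x_{ij})_{i\leq j}$ of $\R^n$ or $\C^n$ with the symmetric matrix $X$ that has these entries. Given probability measures $\nu_{ij}$ on $[-K,K]$ and a real function $\Phi$, we consider
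\begin{equation}\label{model}
\PP(dx)=\frac1{Z_N}\,e^{\Phi(x)}\prod_{i\leq j}\nu_{ij}(dx_{ij}),\qquad H=\frac{X-\E X}{\sqrt N}.
\end{equation}
Both $\Phi$ and the $\nu_{ij}$ may depend on $N$. The eigenvalues of $H$ are $\lambda_1\geq\dots\geq\lambda_N$. Wigner matrices correspond to $\Phi=0$. We ask whether their edge statistics survive when $\Phi$ is turned on.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $g$ for a standard Gaussian vector of $\R^n$. The force $\nabla\Phi$ may be measured in any norm of the following kind.

\begin{definition}\label{def}
A \emph{gauge} is a norm $\|\cdot\|_*$ on $\C^n$ such that $\|\bar z\|_*=\|z\|_*$ and $|z|\leq n\|z\|_*$ for all $z$, and such that $\|g\|_*\leq1$ with probability at least $1-1/n$. For a compact convex set $D\subset\R^n$ put
$$D_R=\{x+z:\ x\in D,\ z\in\C^n,\ \|z\|_*<R\}.$$
The class $\cA(D,R,L)$ consists of the holomorphic functions $\Phi$ on $D_R$ that are real at real points and satisfy $\|\nabla\Phi\|_*\leq L$ on $D_R$.
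\end{definition}

For large $N$, two examples of gauges are
\begin{equation}\label{gauges}
\|x\|_*=\frac{|x|}{2\sqrt n}\qquad\text{and}\qquad\|x\|_*=\frac{\|X\|}{3\sqrt N}.
\end{equation}
With either of them, the bound $\|\nabla\Phi\|_*\leq L$ allows a force of order $L$ on every entry at once, and it allows $\Phi$ to vary by an amount of order $LN^2$.

\subsection{Results}

An event holds \emph{with overwhelming probability} if its complement has probability $O(N^{-q})$ for every $q$.

\begin{theo}\label{main}
For every $K\geq 1$ there is $\varepsilon>0$ with the following property. Assume that for all large $N$
\begin{enumerate}
\item[(H1)] $\Phi\in\cA([-K,K]^n,1/\varepsilon,\varepsilon)$ for some gauge;
\item[(H2)] $|\Var(x_{ij})-1|\leq\varepsilon$ for all $i<j$.
\end{enumerate}
Then there are deterministic $E_N\in[1.9,2.1]$ and $\gamma_N\in[0.9,1.1]$ such that, for every fixed $k$, the vector
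$$\bigl(\gamma_NN^{2/3}(\lambda_j-E_N)\bigr)_{1\leq j\leq k}$$
has the same limit in distribution as $\bigl(N^{2/3}(\lambda_j^{GOE}-2)\bigr)_{1\leq j\leq k}$. In particular, $\lambda_1$ obeys the GOE Tracy--Widom law. Moreover, for every $\epsilon>0$, one has $\lambda_1\leq E_N+N^{-2/3+\epsilon}$ with overwhelming probability.
\end{theo}

The hypotheses are easy to check.

\begin{coro}\label{examples}
Hypothesis (H1) holds for $|\beta|\leq\beta_0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\Phi=\beta P$, where $P$ is any real polynomial of degree at most $d$ with $|P|\leq n$ on the real ball $\{|x|\leq\sqrt n\}$. Here $\beta_0=\beta_0(K,d)>0$.
\item[(b)] $\Phi=\beta N\Tr V(X/\sqrt N)$, where the real function $V$ is the Fourier transform of a compactly supported complex measure. Here $\beta_0=\beta_0(K,V)>0$.
\end{enumerate}
In both cases (H2) also holds if all the $\nu_{ij}$ equal one law $\nu$ of variance $1$ and $\Phi$ is invariant under relabelling of the indices $1,\dots,N$.
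\end{coro}

The law $\nu$ may be discrete and may have a non-zero third moment. Hypothesis (H2) is also automatic if the $\nu_{ij}$ are uniform on $\{-1,1\}$ and $\Phi$ is even. Case (a) thus contains every zero-field Ising model on the entries whose coupling matrix has small operator norm. For typical disorder, it contains the Sherrington--Kirkpatrick and even $p$-spin models at high temperature. In these models all entries interact, and the couplings of a given entry are far from summable.

Polynomial trace potentials are treated with a cut-off on the norm. We state this case for graphs. For $p\in(0,1)$ and a graph $\Gamma$ on $\{1,\dots,N\}$ with $e(\Gamma)$ edges, let $H_\Gamma$ have zero diagonal and off-diagonal entries $(1_{ij\in\Gamma}-p)/\sqrt{Np(1-p)}$. For a real polynomial $V$, consider
\begin{equation}\label{graph}
\PP(\Gamma)\ \propto\ \exp\bigl(h\,e(\Gamma)+\beta N\Tr V(H_\Gamma)\bigr)\,1_{\{\|H_\Gamma\|\leq3\}}.
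\end{equation}

\begin{theo}\label{graphs}
There is $\beta_0(p,V)>0$ such that for $|\beta|\leq\beta_0$ one can choose $h=h_N$, with $h=0$ if $p=1/2$, so that every edge has probability $p+O(N^{-20})$ and the conclusions of Theorem \ref{main} hold for $H_\Gamma$.

If $p=1/2$ and $V(u)=u^3$, the entries of $\sqrt NH_\Gamma$ above the diagonal are pairwise independent fair signs, and yet $|\E N^{-1}\Tr H_\Gamma^3|\geq c|\beta|$ for large $N$, with $c>0$. For $\beta\neq0$, the Tracy--Widom law therefore holds while the semicircle law fails.
\end{theo}

\begin{remark}
The coupling has to be small, and not merely bounded. Take fair signs and $\Phi=\frac2k\sum_{j>k}(\sum_{i\leq k}x_{ij})^2$, whose Hessian has norm $4$. The upper right $k\times(N-k)$ block of $X$ has independent low-temperature Curie--Weiss columns. Their covariance has one eigenvalue at least $ck$, and the others are at most $1$. By Weyl's inequalities, $\lambda_1\geq\sqrt{ck}-2-o(1)$ and $\lambda_2\leq3+o(1)$, so the conclusion fails for large fixed $k$. We do not know whether analyticity can be replaced by a bound on the Hessian.
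\end{remark}

Both theorems rest on the following result, which says that the heat flow can be run backwards from $e^\Phi$ for a time that does not depend on the dimension.

\begin{prop}\label{back}
There are absolute constants $C_0$ and $n_0$ such that the following holds for $n\geq n_0$, every gauge and every $\tau>0$. Let $\Phi\in\cA(D,R,L)$ with $R\geq C_0\sqrt\tau$ and $L\leq1/(C_0\sqrt\tau)$. Then there is $\Psi:\R^n\to\R$, with $\frac1{4\tau}$-Lipschitz gradient, such that
\begin{equation}\label{HS}
\bigl|\Phi(x)-\log\E e^{\Psi(x+\sqrt\tau g)}\bigr|\leq n^{-10}\qquad\text{for all }x\in D.
\end{equation}
If a finite group of orthogonal maps preserves $D$, $\Phi$ and the gauge, then $\Psi$ can be chosen invariant.
\end{prop}

The Tracy--Widom law \cite{TW} was extended by Soshnikov \cite{So} to Wigner matrices with symmetrically distributed entries. For bounded non-symmetric entries, P\'ech\'e and Soshnikov \cite{PS} proved $\lambda_1\leq2+N^{-6/11+\epsilon}$ and predicted the same limit law. After the work of Tao and Vu \cite{TV}, the prediction was confirmed by Erd\H{o}s, Yau and Yin \cite{EYY}, and Lee and Yin \cite{LeeYin} found the optimal tail condition.

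For dependent entries there are two general theories. The first covers correlations that decay in a suitable sense; see Adhikari and Che \cite{AC} and Alt, Erd\H{o}s, Kr\"uger and Schr\"oder \cite{AEKS}. There the density of states is determined by the mean and covariance of the entries, which rules out the example in Theorem \ref{graphs}. The second covers invariant ensembles, where the eigenvectors can be integrated out. We refer to Bourgade, Erd\H{o}s and Yau \cite{BEY}, and to Figalli and Guionnet \cite{FG} for weakly coupled several-matrix models. It allows interactions of order $N^2$, but it needs an invariant reference measure and so excludes discrete entries. The papers \cite{AEKS} and \cite{FG} are the closest to ours. Random regular graphs were treated in \cite{HMY}, and Bourgade and Huang \cite{BH} recently reduced universality to loop equations, which have to be verified for each model.

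Sign matrices with a trace potential were proposed as models of glasses in \cite{CKPR}. Spectra of matrices filled with Gibbs-distributed spins are studied in the physics paper \cite{OSM}. As far as we know, edge universality had not been proved for discrete entries under either a trace potential of order $N^2$ or a general coupling of small operator norm.

\subsection{Sketch of the proof}

By Proposition \ref{back}, we can introduce an auxiliary vector $y$ such that the entries of $X$ are independent given $y$, and the law of $y$ is uniformly log-concave. For quadratic $\Phi$ this is the Hubbard--Stratonovich transformation, in the form used by Bauerschmidt and Bodineau \cite{BB}. Decompositions in a weaker, transport sense are known for interactions of low complexity \cite{EG}. A backward heat flow, for a single entry and a time tending to zero, was used in \cite{EPRSY}.

We prove Proposition \ref{back} in Section 2. We write the forward flow as a stochastic control problem \cite{BD} and truncate the noise. The truncated problem makes sense at complex times. Its approximate semigroup property passes from positive to negative times by the two-constants theorem.

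Given $y$, we have $H=A+W$, where $A$ is a small full matrix and $W$ has independent centered entries. Their variances are not bounded below by a constant times $1/N$, so \cite{AEKS} does not apply. In Sections 3 and 4 we treat $A+W$ by the usual three steps. We prove a local law, starting from the estimates of He, Knowles and Rosenthal \cite{HKR}. We apply the theorem of Landon and Yau \cite{LY} after adding a small Gaussian component. We remove that component by comparison, as in \cite{TV,EYY}. The edge is located by subordination, as for deformed Wigner matrices \cite{Bi,LS}. Finally, log-concavity shows that the edge of $A+W$ varies with $y$ only on the scale $1/N$.

\section{From a Gibbs measure to a mixture of product measures}

\subsection{The heat flow at complex times}

In this subsection and the next, $L=1/100$, the number $b\geq20$ is an absolute constant to be chosen, $\alpha=n^{-b}$, and $n$ is large. We write $D_R^{\R}=D_R\cap\R^n$ and $z\cdot w=\sum_a z_aw_a$. Lipschitz constants refer to the Euclidean norm unless stated otherwise. We begin with three observations.

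\paragraph{Gaussian tails.} The real unit ball of a gauge contains the Euclidean ball of radius $\sqrt{\log n}$. Otherwise it would lie in a slab whose complement has Gaussian measure larger than $1/n$. So $\|\cdot\|_*$ is $(\log n)^{-1/2}$-Lipschitz on $\R^n$. By Gaussian concentration, $\PP(\|g\|_*>b)\leq n^{-(b-1)^2/2}\leq\alpha^9$. Hence
\begin{equation}\label{tail}
\E\bigl[|g|^21_{\{\|g\|_*>b\}}\bigr]\leq(\alpha/n)^2.
\end{equation}

\paragraph{Extension.} Let $h$ be holomorphic on $D_R$ with $\|\nabla h\|_*\leq L$. Cauchy's estimate gives
\begin{equation}\label{hess}
\|\nabla^2h(z)w\|_*\leq L\|w\|_*\qquad(z\in D_{R-1},\ w\in\C^n).
\end{equation}
Suppose that $h\in\cA(D,R,L)$. At real points its Hessian is real symmetric, and by (\ref{hess}) its eigenvalues lie in $[-L,L]$. Thus $\nabla h$ is $L$-Lipschitz on the convex set $D^\R_{R-1}$. By Wells' theorem \cite{We} (see also \cite{ALM}), the pair $(h,\nabla h)$ extends from a subset of $\R^n$ to a function with $M$-Lipschitz gradient on $\R^n$, provided that on this subset
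$$h(y)-h(x)-\tfrac12(\nabla h(x)+\nabla h(y))\cdot(y-x)\leq\tfrac M4|x-y|^2-\tfrac1{4M}|\nabla h(x)-\nabla h(y)|^2.$$
The left side is at most $L|x-y|^2/2$, so $M=3L$ works. We denote such an extension from $D_{R-1}^\R$ by $h^{\rm ext}$.

\paragraph{The forward flow.} Let $f:\R^n\to\R$ have an $M$-Lipschitz gradient, and let $0\leq t\leq1/(2M)$. Put
$$\cL_tf(x)=\log\E e^{f(x+\sqrt t g)}.$$
The Hessian of $\cL_tf$ is the mean of $\nabla^2f$ plus the covariance of $\nabla f$, both under the Gaussian law tilted by $e^f$. That law has Poincar\'e constant at most $2t$. Therefore $\nabla\cL_tf$ is $2M$-Lipschitz.

Let $(B_r)_{0\leq r\leq1}$ be a Brownian motion in $\R^n$, and let $\E_r$ denote conditional expectation given its past at time $r$. The formula of Bou\'e and Dupuis \cite{BD} states that
\begin{equation}\label{BD}
\cL_tf(x)=\sup_uI(u),\qquad I(u)=\E\Bigl[f\Bigl(x+\sqrt tB_1+t\int_0^1u_r\,dr\Bigr)-\frac t2\int_0^1|u_r|^2dr\Bigr],
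\end{equation}
where $u$ runs over square integrable adapted processes. For our $f$ it can be checked directly. With $X_r=x+\sqrt tB_r+t\int_0^ru$, It\^o's formula gives
$$I(u)=\cL_tf(x)-\frac t2\,\E\int_0^1|u_r-\nabla\cL_{t(1-r)}f(X_r)|^2dr.$$
The last term vanishes for the solution of a stochastic equation with Lipschitz drift.

\begin{lemma}\label{complex}
Let $R>3b$, and let $h$ be holomorphic on $D_R$ with $\|\nabla h\|_*\leq L$. There is a function $\cF_th(z)$, holomorphic in $(t,z)\in\{|t|<4\}\times D_{R-3b}$, with the following properties.
\begin{enumerate}
\item[(a)] $\cF_0h=h$, $\|\nabla\cF_th\|_*\leq L$ and $|\cF_th-h|\leq bn^2$. If $h$ depends holomorphically on a parameter, so does $\cF_th$.
\item[(b)] If $h\in\cA(D,R,L)$ and $-4<t<4$, then $\cF_th\in\cA(D,R-3b,L)$.
\item[(c)] Let $h\in\cA(D,R,L)$, and let $f:\R^n\to\R$ have a $6L$-Lipschitz gradient. Suppose that $|f-h|+|\nabla f-\nabla h|\leq\alpha'\leq1$ on $D^\R_{R-2}$. Then, for $0\leq t\leq2$,
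$$|\cL_tf-\cF_th|\leq C(\alpha+\alpha')\quad\text{on }D^\R_{R-3b}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\xi=B_11_{\{\|B_1\|_*\leq b\}}$. For $\theta\in\C$ with $|\theta|<2$ and for $z\in D_{R-3b}$, we look for a random vector $U$ such that
\begin{equation}\label{fix}
U=\nabla h(Z),\qquad Z=z+\theta\xi+\theta^2\int_0^1Y_r\,dr,\qquad Y_r=\E_rU.
\end{equation}
If $\|U\|_*\leq L$ almost surely, then $\|Z-z\|_*\leq2b+4L$, so $Z\in D_{R-2}$. By (\ref{hess}), the map $U\mapsto\nabla h(Z)$ is a contraction, with constant $4L$, of the ball of radius $L$ for the norm $\operatorname{ess\,sup}\|U\|_*$. Its iterates starting from $0$ are holomorphic in $(\theta,z)$ and in any parameter of $h$, and they converge uniformly. So (\ref{fix}) has a unique solution in this ball, and the solution is holomorphic. Define
$$\cF_{\theta^2}h(z)=\E\Bigl[h(Z)-\frac{\theta^2}2\int_0^1Y_r\cdot Y_r\,dr\Bigr].$$
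The symmetry $B\mapsto-B$ shows that the right side is even in $\theta$. It is therefore a holomorphic function of $t=\theta^2$.

(a) Let a dot denote the derivative with respect to $z$ in a direction $w$. Since $\dot Y$ is adapted, $\E[U\cdot\dot Y_r]=\E[Y_r\cdot\dot Y_r]$. The terms containing $\dot Y$ cancel, and the derivative of $\cF_th$ equals $\E U\cdot w$. Thus $\nabla\cF_th=\E U$, which has gauge at most $L$. Since $|\cdot|\leq n\|\cdot\|_*$, we also have $|\cF_th-h|\leq3bLn^2+2L^2n^2\leq bn^2$.

(b) Replacing $(\theta,z)$ by $(\bar\theta,\bar z)$ conjugates the solution of (\ref{fix}). If $t$ is real, then $\bar\theta=\pm\theta$. So $\cF_th$ is real at real points.

(c) We may assume that $t>0$. Take $z=x$ real and $\theta=\sqrt t$, so that $Y$ and $Z$ are real. In $I(Y)$ the argument of $f$ is $Z'=Z+\sqrt t(B_1-\xi)$. We have $Z\in D^\R_{R-2}$ and $|\nabla f(Z)|\leq nL+1$. By (\ref{tail}),
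$$\E|f(Z')-h(Z)|\leq C(\alpha+\alpha'),\qquad\E|\nabla f(Z')-\nabla h(Z)|^2\leq C(\alpha+\alpha')^2.$$
The first bound gives $|I(Y)-\cF_th(x)|\leq C(\alpha+\alpha')$. In the Hilbert space of adapted processes, the gradient of $I$ at $Y$ is $r\mapsto t\,\E_r[\nabla f(Z')-\nabla h(Z)]$. Its norm is at most $Ct(\alpha+\alpha')$. The functional $I$ is strongly concave with modulus $t-6Lt^2\geq t/2$. Hence $0\leq\sup I-I(Y)\leq C(\alpha+\alpha')^2$, and (\ref{BD}) finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{back}}

Replacing $\Phi(x)$ by $\Phi(\sqrt\tau x)$ reduces the statement to $\tau=1$. We take $C_0=7b$, so that $\Phi\in\cA(D,7b,L)$. Put $f_t=\cL_t\Phi^{\rm ext}$ for $0\leq t\leq2$. Its gradient is $6L$-Lipschitz. Lemma \ref{complex}(c), with $\alpha'=0$, gives
\begin{equation}\label{first}
|f_t-\cF_t\Phi|\leq C\alpha\quad\text{on }D^\R_{4b}.
\end{equation}
The difference $f_t-\cF_t\Phi$ has a $1$-Lipschitz gradient on $D^\R_{4b-1}$. This set contains the Euclidean unit ball around each point of $D^\R_{4b-2}$. Taylor's formula with step $\sqrt\alpha$ then shows that $|\nabla f_t-\nabla\cF_t\Phi|\leq C\sqrt\alpha$ on $D^\R_{4b-2}$.

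We apply Lemma \ref{complex}(c) again, at time $1$, to $h=\cF_t\Phi\in\cA(D,4b,L)$ and $f=f_t$. For $0\leq t\leq1$ we have $\cL_1f_t=f_{1+t}$. Together with (\ref{first}), this shows that for each $x\in D$ the function
$$q(t)=\cF_1(\cF_t\Phi)(x)-\cF_{1+t}\Phi(x)$$
satisfies $|q|\leq C\sqrt\alpha$ on $[0,1]$. By Lemma \ref{complex}(a), $q$ is holomorphic and bounded by $3bn^2$ in the disc $|t|<3$.

Let $\varkappa>0$ be the harmonic measure of $[0,1]$, seen from $-1$, in this disc slit along $[0,1]$. It is an absolute constant. The two-constants theorem gives
$$|q(-1)|\leq(C\sqrt\alpha)^{\varkappa}(3bn^2)^{1-\varkappa}.$$
We choose $b=30/\varkappa$. Then $|\cF_1(\cF_{-1}\Phi)(x)-\Phi(x)|\leq Cn^{-13}$.

By Lemma \ref{complex}(b), $\cF_{-1}\Phi\in\cA(D,4b,L)$. Put $\Psi=(\cF_{-1}\Phi)^{\rm ext}$, whose gradient is $3L$-Lipschitz. A third application of Lemma \ref{complex}(c) gives $|\cL_1\Psi-\cF_1(\cF_{-1}\Phi)|\leq C\alpha$ on $D$. This proves (\ref{HS}).

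If there is a symmetry group, then $\cF_{-1}\Phi$ is invariant, by uniqueness in (\ref{fix}). The average of $\Psi$ over the group is again an extension with $3L$-Lipschitz gradient, and we use it instead. \qed

\subsection{The structure of the mixture}\label{mixture}

Let $0<\delta\leq1/100$ and $\tau=10^3K^6/\delta^2$. Let $\Psi$ be any function with $\frac1{4\tau}$-Lipschitz gradient. Define a law on pairs $(x,y)\in\R^n\times\R^n$ by
\begin{equation}\label{joint}
\tilde\PP(dx,dy)\ \propto\ \exp\Bigl(\Psi(y)-\frac{|x-y|^2}{2\tau}\Bigr)\prod_{i\leq j}\nu_{ij}(dx_{ij})\,dy.
\end{equation}
The $x$-marginal has density proportional to $\E e^{\Psi(x+\sqrt\tau g)}$ with respect to $\prod\nu_{ij}$. Given $y$, the $x_{ij}$ are independent. The conditional mean $\bar x_{ij}$ and the conditional variance $s_{ij}\leq K^2$ depend only on $y_{ij}$. Their derivatives are $\tau^{-1}$ times the second and third conditional cumulants, so
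\begin{equation}\label{der}
|\bar x_{ij}'|\leq K^2/\tau,\qquad|s_{ij}'|\leq2Ks_{ij}/\tau.
\end{equation}

Up to a constant, the logarithm of the density of $y$ is $\Psi(y)-|y|^2/(2\tau)+\sum_{i\leq j}\ell_{ij}(y_{ij})$, where $\ell_{ij}''=s_{ij}/\tau^2\leq1/(4\tau)$. It is strongly concave with modulus $1/(2\tau)$. By the standard inequalities for such measures \cite{BGL}, every $1$-Lipschitz function $F$ of $y$ satisfies
\begin{equation}\label{conc}
\Var F\leq2\tau,\qquad\tilde\PP(|F-\tilde\E F|>u)\leq2e^{-u^2/(4\tau)}.
\end{equation}
We write
\begin{equation}\label{split}
\frac{X-\tilde\E X}{\sqrt N}=A+W,\qquad A=A(y)=\frac{\bar X-\tilde\E X}{\sqrt N},\qquad W=\frac{X-\bar X}{\sqrt N}.
\end{equation}

\begin{lemma}\label{good}
Assume that $|\Var(x_{ij})-1|\leq\delta/4$ under $\tilde\PP$ for all $i<j$. Then, with overwhelming probability, $y$ is \emph{good} in the sense that
$$\|A\|\leq\delta,\qquad\max_i\frac1N\sum_{j\neq i}|s_{ij}-1|\leq\delta,\qquad\min_{i\neq j}s_{ij}\geq N^{-1/4}.$$
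\end{lemma}

\begin{proof}
For a real unit vector $v$, the function $v\cdot A(y)v$ is centered and $\sqrt2K^2/(\tau\sqrt N)$-Lipschitz. Its modulus exceeds $\delta/2$ with probability at most $2\exp(-\delta^2\tau N/(32K^4))\leq2e^{-30N}$. A $1/4$-net of the sphere with at most $9^N$ points gives the first bound.

We have $\tilde\E s_{ij}=\Var x_{ij}-\Var\bar x_{ij}$. By (\ref{der}) and (\ref{conc}), $\Var\bar x_{ij}\leq2K^4/\tau$ and $\Var s_{ij}\leq8K^6/\tau$. Hence $\tilde\E|s_{ij}-1|\leq\delta/2$ for $i\neq j$. Each row average is an $O(N^{-1/2})$-Lipschitz function of $y$, so the second bound follows from (\ref{conc}).

Finally, $\log s_{ij}$ is $1$-Lipschitz by (\ref{der}), and $s_{ij}\geq1/2$ with probability at least $1/2$. By (\ref{conc}), $s_{ij}<N^{-1/4}$ has probability at most $Ce^{-c(\log N)^2}$.
\end{proof}

\section{The local law for the conditional matrix}

In this section $H=A+W$, where $A$ is deterministic and the entries $(W_{ij})_{i\leq j}$ are independent and centered. We assume that
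\begin{equation}\label{assW}
\E e^{u\sqrt NW_{ij}}\leq e^{K^2u^2}\quad(u\in\R),\qquad N\E W_{ij}^2=a+T_{ij}\quad(i\neq j),
\end{equation}
where $a\in[1-\delta,1]$ and the real symmetric matrices $A$ and $T$ satisfy
\begin{equation}\label{assA}
\|A\|\leq\delta,\qquad T_{ii}=0,\qquad|T_{ij}|\leq K^2,\qquad\max_i\frac1N\sum_j|T_{ij}|\leq\delta.
\end{equation}
Constants depend only on $K$, and $\delta$ is sufficiently small in terms of $K$. Put $\Lambda=12K$. The net argument used above gives $\|H\|\leq\Lambda-1$ with overwhelming probability.

We write $\av B=N^{-1}\Tr B$ and $\|B\|_2=\av{B^*B}^{1/2}$. The resolvent is $G=(H-z)^{-1}$, with $z$ in
$$\mathbb D=\{z=E+i\eta:\ |E|\leq\Lambda,\ N^{-4/5}\leq\eta\leq\Lambda\}.$$
The notation $\xi\prec\zeta$ means that, for every $\epsilon>0$, $|\xi|\leq N^\epsilon\zeta$ with overwhelming probability. For a matrix, $B\prec\zeta$ means that $v\cdot Bw\prec\zeta$ uniformly in deterministic unit vectors $v,w$. All such bounds are uniform in $z$ and in the ensemble. A polynomially fine grid and Lipschitz continuity make them simultaneous in $z$.

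\subsection{The deterministic equation}\label{det}

Let $B_j=\diag(T_{j1},\dots,T_{jN})$, and define the diagonal matrix
$$\cT[Y]=\frac1N\sum_jY_{jj}B_j,\qquad\text{so that}\qquad\cT[Y]_{ii}=\av{B_iY}.$$
We have $\|\cT[Y]\|\leq\delta\max_j|Y_{jj}|$ and, by the Schur test, $\|\cT[Y]\|_2\leq\delta\|Y\|_2$.

For $\omega$ in the annulus $\Omega=\{(8\Lambda)^{-1}<|\omega|<8\Lambda\}$, the contraction principle gives a unique solution of
\begin{equation}\label{Meq}
M(\omega)=(A-\omega-\cT[M(\omega)])^{-1},\qquad\|M(\omega)\|\leq16\Lambda.
\end{equation}
It is holomorphic, symmetric, and real for real $\omega$. Moreover $M(\omega)=-1/\omega+O(\delta)$. If $M_1$ solves the same equation with data $(A_1,\cT_1)$, then
$$M-M_1=M\bigl(A_1-A+\cT[M-M_1]+(\cT-\cT_1)[M_1]\bigr)M_1.$$
It follows that
\begin{equation}\label{stab}
\|M-M_1\|_2\leq C\|A-A_1\|_2+C\|(\cT-\cT_1)[M_1]\|_2,
\end{equation}
and the same inequality holds for the operator norm.

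Put
$$\mu(\omega)=\av{M(\omega)},\qquad J_a(\omega)=\omega-a\mu(\omega)=\omega+1/\omega+O(\delta).$$
Let $|z|<3\Lambda$. By Rouch\'e's theorem, $J_a(\omega)=z$ has exactly two roots $\omega_1,\omega_2$ in $\Omega$, and their moduli lie between $(5\Lambda)^{-1}$ and $5\Lambda$. The maximum principle, applied to $(J_a(\omega)-z)/((\omega-\omega_1)(\omega-\omega_2))$ and to its inverse, gives
\begin{equation}\label{factor}
|J_a(\omega)-z|\asymp|\omega-\omega_1|\,|\omega-\omega_2|\qquad\text{for }(6\Lambda)^{-1}\leq|\omega|\leq6\Lambda.
\end{equation}
By the residue formula, $\sigma=\omega_1+\omega_2$ and $(\omega_1-\omega_2)^2$ are holomorphic in $z$ and real on the real axis. They equal $z+O(\delta)$ and $z^2-4+O(\delta)$. So we can label the roots by
\begin{equation}\label{roots}
\omega_{1,2}(z)=\tfrac12\bigl(\sigma(z)\pm e(z)r(z)\bigr),\qquad r(z)=\sqrt{(z-E_-)(z-E_+)}.
\end{equation}
Here $E_\pm=\pm2+O(\delta)$ are real, and $e=1+O(\delta)$ is holomorphic and real on the real axis. The branch of $r$ is holomorphic off $[E_-,E_+]$, with $r\sim z$ at infinity.

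Define $m(z)=\mu(\omega_1(z))=(\omega_1(z)-z)/a$ and $\kappa=\min_\pm|E-E_\pm|$. On $\mathbb D$, formula (\ref{roots}) shows that both $2a\im m$ and $-2\im\omega_2$ equal $\im r-\eta+O(\delta\im r)$. Up to a real additive constant and a positive factor of order one, $r-z$ is the Stieltjes transform of the semicircle law on $[E_-,E_+]$. In particular $\im r-\eta\asymp\im r$. We obtain, on $\mathbb D$,
\begin{equation}\label{sqrt}
\im m\asymp\im\omega_1\asymp\begin{cases}\sqrt{\kappa+\eta},&E\in[E_-,E_+],\\ \eta/\sqrt{\kappa+\eta},&E\notin[E_-,E_+],\end{cases}\qquad|\omega_1-\omega_2|\asymp\sqrt{\kappa+\eta}.
\end{equation}
We also obtain $\im\omega_2<0$ and $0.9\leq|\omega_1|\leq2\Lambda$.

Write $M_z=M(\omega_1(z))$. The function $M(\omega)+1/\omega$ is $O(\delta)$ and real on the real axis, so its imaginary part at $\omega_1$ is $O(\delta\im\omega_1)$. Therefore $\im M_z$ is positive definite and $\|\im M_z\|\leq C\im m$.

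At $z=E_+$ the two roots coincide, so their common value $\omega_+=1+O(\delta)$ is a critical point of $J_a$. Since $J_a''\asymp1$ on $[1/2,2]$,
\begin{equation}\label{edge}
E_+=J_a(\omega_+)=\min_{[1/2,2]}J_a.
\end{equation}

The aim of this section is the following result.

\begin{prop}\label{local}
Let $\psi=\sqrt{\im m/(N\eta)}+1/(N\eta)$. On $\mathbb D$,
\begin{equation}\label{ll}
G-M_z\prec\psi,\qquad\av G-m\prec\frac{\psi^2}{\sqrt{\kappa+\eta}+\psi}\leq\frac C{N\eta}.
\end{equation}
For every $\epsilon>0$, with overwhelming probability, all eigenvalues of $H$ are within $N^{-2/3+\epsilon}$ of $[E_-,E_+]$.
\end{prop}

\subsection{The probabilistic input}

Let $\mathcal S[Y]=\E WYW$ and $\Pi^\sharp(Y)=I+(z-A+\mathcal S[Y])Y$. Let $M_z^\sharp$ be the unique zero of $\Pi^\sharp$ with non-negative imaginary part. We use Theorem 1.5 of \cite{HKR}, whose hypotheses on $W$ follow from (\ref{assW}), with $c_0=1/(20\Lambda)$.

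\begin{fact}[He, Knowles and Rosenthal]\label{HKRfact}
Let $z\in\mathbb D$. Suppose that $\|M^\sharp_z\|\leq C$ and $G-M^\sharp_z\prec\phi$ for a deterministic $\phi\in[N^{-1},N^{c_0}]$. Put $\zeta^2=(\|\im M^\sharp_z\|+\phi+\eta)/(N\eta)$. Then $\Pi^\sharp(G)\prec(1+\phi)^3\zeta$. Moreover $\av{B\Pi^\sharp(G)}\prec(1+\phi)^6\zeta^2$ for every deterministic $B$ of bounded norm.
\end{fact}

We translate this to our notation. For symmetric $Y$ we have $\mathcal S[Y]=a\av Y+\cT[Y]+\mathcal R[Y]$, where $\mathcal R[Y]_{ij}=N^{-1}c_{ij}Y_{ij}$ with bounded coefficients $c_{ij}$. Thus
$$\|\mathcal R[Y]\|_2\leq CN^{-1}\|Y\|_2,\qquad\|\mathcal R[Y]\|\leq CN^{-1/2}\|Y\|.$$
The construction of Section \ref{det}, with $\cT+\mathcal R$ in place of $\cT$, produces a zero of $\Pi^\sharp$ with positive imaginary part. This zero is $M^\sharp_z$. By (\ref{stab}), the replacement changes $J_a$ by $O(1/N)$. It then changes $\sigma$, $e$ and $E_\pm$ by $O(1/N)$, and $\omega_1$ by $O(N^{-1/2})$. Hence $\|M^\sharp_z-M_z\|\leq CN^{-1/2}$.

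Now set
$$\hat\omega=z+a\av G,\qquad\Pi=I+(\hat\omega-A+\cT[G])G=\Pi^\sharp(G)-\mathcal R[G]G.$$
Suppose that $G-M_z\prec\phi$ with $cN^{-1/2}\leq\phi\leq N^{c_0}$. We claim that
\begin{equation}\label{Pi}
\Pi\prec(1+\phi)^3\zeta,\qquad\av{B\Pi}\prec(1+\phi)^6\zeta^2,\qquad\text{where now }\zeta^2=\frac{\im m+\phi}{N\eta}.
\end{equation}
Since $\eta\leq C\im m$, only the term $\mathcal R[G]G$ needs attention. The Ward identity $G^*G=\im G/\eta$ gives $N^{-1}|Gw|^2\prec\zeta^2$ for unit $w$. With $v^j=(c_{ij}v_i)_i$, the Cauchy--Schwarz inequality gives
$$v\cdot\mathcal R[G]Gw=\frac1N\sum_j(v^j\cdot Ge_j)(Gw)_j\prec(1+\phi)\zeta.$$
Also $|\av{B\mathcal R[G]G}|\leq CN^{-1}\|G\|_2^2\prec\zeta^2$. This proves (\ref{Pi}).

\subsection{A first bound}

Let $\mathcal E(z)$ be the event that $\max_i|G_{ii}|\leq4$ and $|\hat\omega|\geq1/2$. On this event put $\hat M=M(\hat\omega)$ and $U=G-\hat M$. Then $a\av U=J_a(\hat\omega)-z$, and (\ref{factor}) gives
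\begin{equation}\label{quad}
|\hat\omega-\omega_1|\,|\hat\omega-\omega_2|\leq C|\av U|.
\end{equation}

\begin{lemma}\label{series}
If $\Pi\prec\zeta$ for a deterministic $\zeta\geq1/N$, then $1_{\mathcal E(z)}U\prec N^{1/100}\zeta$.
\end{lemma}

\begin{proof}
We work on $\mathcal E(z)$, where $\|A-\cT[G]\|\leq5\delta$. Let
$$Q=(A-\cT[G]-\hat\omega)^{-1}=-\sum_{k\geq0}\hat\omega^{-k-1}(A-\cT[G])^k.$$
The definition of $\Pi$ gives $G=Q-Q\Pi$. Put $k_0=\lceil4\log N/\log(1/(10\delta))\rceil$. Since $\|\Pi\|\leq CN^2$ always, the terms with $k>k_0$ contribute $O(N^{-2})$ to $Q\Pi$.

For $k\leq k_0$, we expand $(A-N^{-1}\sum_jG_{jj}B_j)^k$ into words in the deterministic matrices $A,B_1,\dots,B_N$, and bound each $|G_{jj}|$ by $4$. Fix $q\geq1$ and $\epsilon>0$. For large $N$, the $L^q$ norm of $v\cdot\Pi w$ is at most $N^\epsilon\zeta|v||w|$ for all deterministic $v,w$. By Minkowski's inequality, for unit $v,w$,
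$$\bigl\|1_{\mathcal E(z)}\,v\cdot(A-\cT[G])^k\Pi w\bigr\|_{L^q}\leq(1+4K^2)^kN^\epsilon\zeta.$$
For small $\delta$ we have $(2+8K^2)^{k_0}\leq CN^{1/100}$. Hence $1_{\mathcal E(z)}Q\Pi\prec N^{1/100}\zeta$.

Finally, $U=(Q-\hat M)-Q\Pi$, and $Q-\hat M=Q\cT[U]\hat M$ has norm at most $C\delta\max_i|U_{ii}|$. Taking diagonal entries bounds $\max_i|U_{ii}|$. The bound for general $v,w$ follows.
\end{proof}

\begin{lemma}\label{branch}
Let $z\in\mathbb D$. Suppose that $|\hat\omega-\omega_1||\hat\omega-\omega_2|\leq\vartheta^2$ on the vertical segment from $E+i\Lambda$ to $z$, where $0<\vartheta\leq1$ is non-increasing in $\eta$ up to a constant factor. Then, at $z$,
$$|\hat\omega-\omega_1|\leq\frac{C\vartheta^2}{\sqrt{\kappa+\eta}+\vartheta}.$$
\end{lemma}

\begin{proof}
At each point, $\hat\omega$ is within $\vartheta$ of one of the roots. Let $C_1$ be a large constant. If $\sqrt{\kappa+\eta}\leq C_1\vartheta$ at $z$, the claim follows from (\ref{sqrt}). Otherwise $|\omega_1-\omega_2|>3\vartheta$ on the whole segment, and by continuity the nearer root is always the same. At the top, $\im\hat\omega\geq\Lambda$ and $\im\omega_2<0$, so that root is $\omega_1$. Then $|\hat\omega-\omega_2|\geq|\omega_1-\omega_2|/2$, and the claim follows.
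\end{proof}

We now show that, on all of $\mathbb D$,
\begin{equation}\label{weak}
\mathcal E(z)\text{ has overwhelming probability},\qquad\hat\omega-\omega_1\prec N^{-0.03},\qquad G-M_z\prec N^{-0.03}.
\end{equation}
Assume that $G\prec N^{c_0}$ on $\mathbb D\cap\{\eta\geq\eta_0\}$. This is trivial for $\eta_0=1$. By (\ref{Pi}), $\Pi\prec N^{-0.08}$ in this region. Apply Lemma \ref{series} on a fine grid. With overwhelming probability, $\max_i|U_{ii}|\leq N^{-0.06}$ at every point of the region where
\begin{equation}\label{inner}
\max_i|G_{ii}|\leq3\quad\text{and}\quad|\hat\omega|\geq2/3.
\end{equation}
Condition (\ref{inner}) holds at $\eta=\Lambda$. We decrease $\eta$. As long as (\ref{inner}) holds, (\ref{quad}) and Lemma \ref{branch} give $|\hat\omega-\omega_1|\leq CN^{-0.03}$. This implies the stronger bounds $\max_i|G_{ii}|\leq2$ and $|\hat\omega|\geq0.8$. So (\ref{inner}) persists down to $\eta_0$. With Lemma \ref{series}, this proves (\ref{weak}) for $\eta\geq\eta_0$.

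In particular, $G\prec1$ at height $\eta_0$. For real $v,w$, the function $\eta\im(v\cdot Gv)$ is non-decreasing in $\eta$, and
$$|\partial_\eta(v\cdot Gw)|\leq\frac{\im(v\cdot Gv)+\im(w\cdot Gw)}{2\eta}.$$
Hence $G\prec N^{c_0}$ for $\eta\geq\eta_0N^{-c_0}$. A bounded number of such steps proves (\ref{weak}).

\subsection{Refining the bound}

\begin{proof}[Proof of Proposition \ref{local}]
Suppose that $G-M_z\prec\phi$ on $\mathbb D$, where $cN^{-1/2}\leq\phi\leq N^{-0.03}$ and $\phi$ is non-increasing in $\eta$ up to a constant factor. By (\ref{sqrt}), the function $\zeta$ in (\ref{Pi}) has the same properties, and $\zeta\leq CN^{-1/10}$. Lemma \ref{series} gives $U\prec N^{1/100}\zeta$. From (\ref{Meq}) and the definition of $\Pi$,
\begin{equation}\label{Ueq}
U=\hat M\cT[U]\hat M+\hat M\cT[U]U-\hat M\Pi.
\end{equation}
By (\ref{weak}), $\hat M$ equals a Taylor polynomial of bounded degree in $\hat\omega-\omega_1$, up to an error of norm $\prec N^{-10}$. The coefficients are deterministic and bounded. So in the estimates below $\hat M$ can be treated as a bounded deterministic matrix.

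For deterministic $v,w$ we have
\begin{equation}\label{square}
v\cdot\cT[U]Uw=\frac1N\sum_jU_{jj}\,(B_jv)\cdot Uw.
\end{equation}
The second term of (\ref{Ueq}) is therefore $\prec N^{1/50}\zeta^2\leq\zeta$. The third is $\prec\zeta$. The first has norm at most $C\delta\max_i|U_{ii}|$. Taking diagonal entries first, we obtain $U\prec\zeta$. By (\ref{square}), the second term of (\ref{Ueq}) is now $\prec\zeta^2$.

Multiply (\ref{Ueq}) by $B_i$ and take the normalized trace. Since $\av{|B_i|}\leq\delta$, we get
$$|\cT[U]_{ii}|\leq C\delta\|\cT[U]\|+\xi_i\qquad\text{with }\xi_i\prec\zeta^2.$$
The matrix $\cT[U]$ is diagonal, so $\|\cT[U]\|\prec\zeta^2$. The normalized trace of (\ref{Ueq}) then gives $\av U\prec\zeta^2$. By (\ref{quad}) and Lemma \ref{branch},
$$a(\av G-m)=\hat\omega-\omega_1\prec\frac{\zeta^2}{\sqrt{\kappa+\eta}+\zeta},\qquad G-M_z=U+(\hat M-M_z)\prec\zeta.$$
So $\phi$ may be replaced by $\zeta$, and $\zeta\leq\psi+\sqrt{\phi\psi}$. After a bounded number of iterations, starting from $\phi=N^{-0.03}$, we reach $\phi\leq N^\epsilon\psi$ for any given $\epsilon>0$. This proves the first two bounds in (\ref{ll}). The last inequality there follows from $\im m\leq C\sqrt{\kappa+\eta}$.

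Finally, let $\eta=N^{-2/3}$ and let $E\notin[E_-,E_+]$ satisfy $|E|\leq\Lambda$ and $\kappa\geq N^{-2/3+\epsilon}$. Then $\psi\leq CN^{-1/3}$. By (\ref{sqrt}) and (\ref{ll}), $\im\av G\prec N^{-1/3-\epsilon/2}$. An eigenvalue at $E$ would force $\im\av G\geq N^{-1/3}$, so there is none.
\end{proof}

\section{The scale $N^{-2/3}$}

We now fix $\delta=\delta(K)$. Let $H=A+W$ be the matrix (\ref{split}), conditioned on a good $y$. It satisfies (\ref{assW}) and (\ref{assA}) with $a=1$ and $T_{ij}=s_{ij}-1$ for $i\neq j$. Moreover $|\sqrt NW_{ij}|\leq2K$. Write $J=J_1$, let $E_+$ and $\omega_+$ be given by (\ref{edge}), and put
$$\gamma=(J''(\omega_+)/2)^{-1/3}=1+O(\delta).$$

\begin{prop}\label{cond}
Along every sequence of good $y$, the vector $(\gamma N^{2/3}(\lambda_j-E_+))_{j\leq k}$ has the GOE limit.
\end{prop}

Put $t=N^{-1/4}$. Define $W^\circ_{ij}=\sqrt{1-t/s_{ij}}\,W_{ij}$ for $i\neq j$, and $W^\circ_{ii}=W_{ii}$. Let $W^{GOE}$ be an independent GOE matrix with off-diagonal variance $1/N$, and set
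$$H^\circ=A+W^\circ,\qquad\tilde H=H^\circ+\sqrt t\,W^{GOE}.$$
We prove the proposition first for $\tilde H$ and then for $H$.

\subsection{The matrix with a Gaussian component}

We use Theorem 2.2 and Lemma 2.3 of \cite{LY}, stated here for an upper edge.

\begin{fact}[Landon and Yau]\label{LYfact}
Let $Y$ be a deterministic real symmetric matrix of bounded norm, and put $m_Y(z)=\av{(Y-z)^{-1}}$. Let $\eta_*=N^{-\varphi}$ with $0<\varphi\leq2/3$, and let $N^\epsilon\sqrt{\eta_*}\leq t\leq N^{-\epsilon}$. Suppose that $Y$ has no eigenvalue above $E_0+\eta_*$ and that, with $\kappa=|E-E_0|$,
\begin{align*}
\im m_Y(E+i\eta)&\asymp\eta/\sqrt{\kappa+\eta}&&\text{for }E_0\leq E\leq E_0+1,\quad\eta_*\leq\eta\leq10,\\
\im m_Y(E+i\eta)&\asymp\sqrt{\kappa+\eta}&&\text{for }E_0-1\leq E\leq E_0,\quad\eta_*+\sqrt{\eta_*\kappa}\leq\eta\leq10.
\end{align*}
Let $\hat\xi$ be the unique critical point of $\hat F(\xi)=\xi-tm_Y(\xi)$ to the right of the spectrum of $Y$. Put $\hat E=\hat F(\hat\xi)$, which is the upper edge of the free convolution \cite{Bi}, and put $\hat\gamma=(t^2\hat F''(\hat\xi)/2)^{-1/3}$. Then the $k$ largest eigenvalues of $\hat\gamma N^{2/3}(Y+\sqrt tW^{GOE}-\hat E)$ have the GOE limit.
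\end{fact}

Proposition \ref{local} applies to $H^\circ$, with the same $A$ and $T$ and with $a=1-t$. In particular the function $\mu$ is the same. We mark the other objects attached to $H^\circ$ by a circle.

Take $Y=H^\circ$, $E_0=E^\circ_+$ and $\eta_*=N^{-3/5}$, and let $\eta\geq\eta_*$. For $E\leq E_0$ we have $1/(N\eta)\leq N^{-1/10}\sqrt{\kappa+\eta}$. For $E\geq E_0$ we have
$$\psi^2\leq\frac C{N\sqrt\eta}+\frac C{(N\eta)^2}\leq CN^{-1/10}\eta.$$
In both cases (\ref{ll}) gives $m_Y-m^\circ\prec N^{-1/10}\im m^\circ$. So the hypotheses of Fact \ref{LYfact} hold with overwhelming probability. It remains to show that
\begin{equation}\label{ident}
\hat E-E_+\prec t^3=N^{-3/4},\qquad\hat\gamma-\gamma\prec t.
\end{equation}

Since $J'(\omega_+)=0$, we have $\mu'(\omega_+)=1$. Also $J_{1-t}=J+t\mu$, so $J_{1-t}'(\omega_+)=t$. Put $\xi_0=J_{1-t}(\omega_+)$. By (\ref{edge}) and uniform convexity, $\xi_0-E_+^\circ\asymp t^2$. The point $\omega_+$ is the larger root of $J_{1-t}(\omega)=\xi_0$, so $\omega_1^\circ(\xi_0)=\omega_+$. The function
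$$F(\xi)=\xi-tm^\circ(\xi)=J(\omega_1^\circ(\xi))$$
therefore satisfies
\begin{equation}\label{F}
F(\xi_0)=E_+,\qquad F'(\xi_0)=0,\qquad t^2F''(\xi_0)=J''(\omega_+).
\end{equation}

Consider the closed disc with center $\xi_0$ and radius $\rho=(\xi_0-E_+^\circ)/2\asymp N^{-1/2}$. With overwhelming probability, its distance from the spectrum of $Y$ is at least $\rho/2$. On the disc we then have
$$|m_Y'|\leq C\rho^{-1}\im m_Y(\xi_0+i\rho)\leq C/t.$$
By (\ref{roots}), also $|(m^\circ)'|\leq C/t$ there.

On the boundary circle, (\ref{ll}) gives $m_Y-m^\circ\prec1/(N|\im\xi|)$ when $|\im\xi|\geq N^{-4/5}$. On the two remaining arcs, the derivative bounds give $|m_Y-m^\circ|\leq Ct$. By Cauchy's formula, on the disc of radius $\rho/2$,
$$m_Y-m^\circ\prec\frac1{N\rho}+\frac{tN^{-4/5}}\rho\leq Ct^2.$$
On the disc of radius $\rho/4$, Cauchy's estimates now give
$$\hat F-F\prec t^3,\qquad\hat F'-F'\prec t,\qquad\hat F''-F''\prec t^{-1},\qquad|F'''|\leq Ct^{-4}.$$
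By (\ref{F}), $\hat F'$ changes sign between $\xi_0-N^\epsilon t^3$ and $\xi_0+N^\epsilon t^3$ for every small $\epsilon>0$. So $\hat\xi-\xi_0\prec t^3$, and (\ref{ident}) follows. This proves Proposition \ref{cond} for $\tilde H$.

\subsection{Removing the Gaussian component}

We pass from $H$ to $\tilde H$ by replacing one entry and its transpose at a time. All the intermediate matrices satisfy (\ref{assW}) with $a=1$ and the same $A,T$. Proposition \ref{local} holds uniformly for them.

Put $\ell=N^{-2/3}$, $w=N^{1/100}\ell$ and $\eta=N^{-1/50}\ell$. Let $f$ be a fixed smooth function that equals $0$ near $-\infty$ and $1$ near $+\infty$. Let $\chi$ be a smooth function supported in $[-2,2]$ that equals $1$ on $[-1,1]$. Define
$$f_N(u)=f\Bigl(\frac{u-E_+}\ell\Bigr)\chi\Bigl(\frac{u-E_+}w\Bigr),\qquad Y_f=\frac1\pi\int f_N(u)\im\Tr G(u+i\eta)\,du.$$
The Poisson integral of $f_N$ at $\lambda+i\eta$ differs from $f_N(\lambda)$ by at most
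$$C\,\frac\eta\ell\cdot\frac{w^2}{(\lambda-E_+)^2+w^2}.$$
For $|\lambda-E_+|\leq4w$ this follows from $|f_N(\lambda+u)+f_N(\lambda-u)-2f_N(\lambda)|\leq C\min(1,u^2/\ell^2)$. For other $\lambda$ it follows from the size of the support of $f_N$. The sum of these errors over the eigenvalues is $C(\eta/\ell)Nw\im\av{G(E_++iw)}\prec N^{-1/200}$. With overwhelming probability there is no eigenvalue above $E_++w$. Hence
\begin{equation}\label{smooth}
Y_f-\sum_jf\Bigl(\frac{\lambda_j-E_+}\ell\Bigr)\prec N^{-1/200}.
\end{equation}

Let $\partial$ be the derivative with respect to the entry $H_{ij}=H_{ji}$. Since $\partial\Tr G=-(2-\delta_{ij})\partial_uG_{ij}$, integration by parts gives
$$\partial Y_f=\frac{2-\delta_{ij}}\pi\int f_N'(u)\im G_{ij}(u+i\eta)\,du,\qquad\int|f_N'|\leq C.$$
Higher derivatives have the same form, with $G_{ij}$ replaced by a real linear combination of products of entries of $G$. For $|u-E_+|\leq2w$, (\ref{sqrt}) and (\ref{ll}) give, with overwhelming probability,
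$$\max_{k,l}|G_{kl}|\leq C,\qquad\max_{k,l}|\im G_{kl}|\leq CN^{-0.3}.$$
By the resolvent identity, these bounds persist when $H_{ij}$ is changed by at most $N^{-0.4}$. Let $O$ be a smooth function, bounded together with its derivatives, of finitely many variables $Y_f$. It follows that $|\partial^qO|\leq CN^{-0.3}$ for $1\leq q\leq4$, uniformly over such changes. On the exceptional event these derivatives are bounded by a fixed power of $N$.

We expand $O$ to third order around $H_{ij}=A_{ij}$. The coefficients are independent of both versions of the entry. For $i\neq j$, the two versions have the same mean and variance. Since $\E|\sqrt NW_{ij}|^3\leq2Ks_{ij}$, their third centered moments differ by at most
$$\bigl(1-(1-t/s_{ij})^{3/2}\bigr)\,2Ks_{ij}N^{-3/2}\leq3KtN^{-3/2}.$$
So one off-diagonal replacement changes $\E O$ by at most $CN^{-0.3}(tN^{-3/2}+N^{-2})$. One diagonal replacement changes it by at most $CN^{-1.3}$. Summing,
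\begin{equation}\label{compare}
|\E O(H)-\E O(\tilde H)|\leq CN^{-1/20}.
\end{equation}

The event $\lambda_j\leq E_++u_j\ell$ says that at most $j-1$ eigenvalues exceed $E_++u_j\ell$. For $\theta>0$, choose $f_j$ increasing from $0$ to $1$ on $[u_j,u_j+\theta]$. Choose $O$ with values in $[0,1]$, equal to $1$ if $Y_{f_j}\leq j-2/3$ for all $j\leq k$, and equal to $0$ if $Y_{f_j}\geq j-1/3$ for some $j\leq k$. By (\ref{smooth}) and (\ref{compare}),
$$\PP\bigl(\lambda_j(H)\leq E_++u_j\ell,\ j\leq k\bigr)\leq\PP\bigl(\lambda_j(\tilde H)\leq E_++(u_j+\theta)\ell,\ j\leq k\bigr)+o(1).$$
The same inequality holds with $H$ and $\tilde H$ exchanged. Letting $N\to\infty$ and then $\theta\to0$ proves Proposition \ref{cond}. \qed

\subsection{Averaging over the mixture}

\begin{prop}\label{mix}
Under the hypothesis of Lemma \ref{good}, the conclusions of Theorem \ref{main} hold for the matrix (\ref{split}) under $\tilde\PP$. With overwhelming probability its norm is at most $3$.
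\end{prop}

\begin{proof}
Let $y$ and $y'$ be good. By (\ref{der}),
$$\|A(y)-A(y')\|_2\leq\frac{C|y-y'|}N.$$
By the Cauchy--Schwarz inequality and (\ref{der}), for any $Y$ of bounded norm,
$$\|(\cT_y-\cT_{y'})[Y]\|_2^2\leq\frac C{N^2}\sum_{i\neq j}|s_{ij}(y)-s_{ij}(y')|^2\leq\frac{C|y-y'|^2}{N^2}.$$
By (\ref{stab}), the functions $J$ attached to $y$ and $y'$ differ by at most $C|y-y'|/N$ on $\Omega$. The same then holds for their first two derivatives on $[1/2,2]$, where both functions are uniformly convex. So $E_+$, $\omega_+$ and $\gamma$ are $C/N$-Lipschitz functions on the set of good $y$.

Extend $E_+$ and $\gamma$ to $\R^n$ with the same Lipschitz constants, and with values in $[1.9,2.1]$ and $[0.9,1.1]$. Let $E_N$ and $\gamma_N$ be the means of the extensions. By (\ref{conc}),
$$E_+-E_N\prec1/N,\qquad\gamma-\gamma_N\prec1/N.$$
The convergence in Proposition \ref{cond} holds along every sequence of good $y$, so it is uniform in good $y$. We integrate over $y$ and use Lemma \ref{good}. The bounds on $\lambda_1$ and on the norm follow from Proposition \ref{local}.
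\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
With $\tau$ as in Section \ref{mixture}, take $\varepsilon=\min(\delta/8,\,1/(C_0\sqrt\tau))$. By (H1), Proposition \ref{back} applies with $D=[-K,K]^n$. Use the resulting $\Psi$ in (\ref{joint}). By (\ref{HS}), the density of $\PP$ with respect to the $x$-marginal of $\tilde\PP$ is $1+O(n^{-10})$. The means and variances of the entries under the two laws thus differ by $O(n^{-10})$. So (H2) implies the hypothesis of Lemma \ref{good}, and the matrices in (\ref{model}) and (\ref{split}) differ by $O(N^{-19})$ in norm. The theorem follows from Proposition \ref{mix}.
\end{proof}

\section{Appendix. The proofs of Corollary \ref{examples} and Theorem \ref{graphs}}

\begin{proof}[Proof of Corollary \ref{examples}]
(a) We use the first gauge in (\ref{gauges}). The polynomial $q(u)=P(\sqrt nu)/n$ is bounded by $1$ on the real unit ball. By restriction to lines, its homogeneous parts are bounded there by a constant depending only on $d$. By polarization, so are the associated multilinear forms and their complex extensions. Hence $|\nabla q(u)|\leq C(K,d)$ for complex $u$ with $|u|\leq K+2/\varepsilon$. This gives $\|\nabla\Phi\|_*\leq C(K,d)|\beta|$ on the required domain.

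(b) We use the second gauge. At a complex symmetric matrix $Z$,
\begin{equation}\label{grad}
\partial_{ij}\Phi=(2-\delta_{ij})\,\beta\sqrt N\,V'(Z/\sqrt N)_{ij},\qquad\text{so}\qquad\|\nabla\Phi\|_*\leq|\beta|\,\|V'(Z/\sqrt N)\|.
\end{equation}
On the required domain, $Z/\sqrt N=Y+B$ with $Y$ real symmetric and $\|B\|\leq3/\varepsilon$. For real $\xi$ we have $\|e^{i\xi(Y+B)}\|\leq e^{|\xi|\|B\|}$. The Fourier representation of $V'$ gives $\|\nabla\Phi\|_*\leq C(K,V)|\beta|$.

We turn to (H2). Both gauges satisfy $|z|\leq5\sqrt n\|z\|_*$, so $|\nabla\Phi|^2\leq C\beta^2n$ on the cube. By invariance under relabelling, $\E|\partial_{ij}\Phi|\leq C|\beta|$ for each $i<j$. By (\ref{hess}), also $|\partial_{ij}^2\Phi|\leq C|\beta|$. Given the other entries, the law of $x_{ij}$ is therefore $\nu$ tilted by the exponential of a function with oscillation at most $C(|\partial_{ij}\Phi(x)|+|\beta|)$. The total variation distance from $\nu$ is at most this oscillation. Taking expectations, the law of $x_{ij}$ is within $C|\beta|$ of $\nu$. This gives (H2) for small $\beta_0$.
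\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
Put $X=\sqrt NH_\Gamma$, and let $K\geq1$ be the larger modulus of the two possible off-diagonal values. We use the second gauge, the set $D=\{\|X\|\leq3\sqrt N\}$, and $\Phi=\beta N\Tr V(X/\sqrt N)$. By (\ref{grad}), $\Phi\in\cA(D,1/\varepsilon,\varepsilon)$ for $|\beta|\leq\beta_0$. Proposition \ref{back} provides a function $\Psi$ that is invariant under conjugation by signed permutation matrices. It does not depend on $h$.

In (\ref{joint}), let $\nu_{ii}$ be the point mass at $0$. For $i<j$, let $\nu_{ij}$ give weights in the ratio $e^h:1$ to the values for an edge and a non-edge. Under $\tilde\PP$, all edges have the same probability. It is continuous in $h$, and it tends to $0$ and $1$ as $h\to-\infty$ and $h\to+\infty$. Choose $h$ so that it equals $p$. If $p=1/2$, sign invariance shows that $h=0$ works.

The off-diagonal entries now have mean $0$ and variance $1$ under $\tilde\PP$. Proposition \ref{mix} applies, and it shows in particular that $x\in D$ with overwhelming probability. By (\ref{HS}), the law (\ref{graph}) has density $(1+O(n^{-10}))1_D$ with respect to the $x$-marginal of $\tilde\PP$. This proves the first assertion.

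Now let $p=1/2$ and $V(u)=u^3$. The law (\ref{graph}) is invariant under changing the signs of all entries at one vertex. For two distinct edges, some vertex belongs to exactly one of them. So the entries are centered and uncorrelated, and for signs this means pairwise independence.

Put
$$\Theta=N\Tr H_\Gamma^3=6N^{-1/2}\sum_{i<j<k}x_{ij}x_{jk}x_{ik}.$$
Then $\frac d{d\beta}\E\Theta=\Var\Theta$. At $\beta=0$ we have $\E\Theta=0$, by the symmetry $X\mapsto-X$. Given $y$, the monomials of distinct centered entries $x_{ij}-\bar x_{ij}$ are orthogonal under $\tilde\PP$. Keeping only the cubic ones,
$$\Var(\Theta\mid y)\geq\frac{36}N\sum_{i<j<k}s_{ij}s_{jk}s_{ik}.$$
For good $y$, at most $\delta N^2$ pairs $i<j$ have $s_{ij}<1/2$. Since $\delta\leq1/100$, the right side is at least $cN^2$. We have $|\Theta|\leq N^{5/2}$, and the two laws of $x$ are within $O(N^{-20})$ in total variation. So $\Var\Theta\geq cN^2$ also under (\ref{graph}), with a smaller $c$, uniformly in $|\beta|\leq\beta_0$. Integrating in $\beta$ gives $|\E N^{-1}\Tr H_\Gamma^3|\geq c|\beta|$. As $\|H_\Gamma\|\leq3$, this excludes convergence to the semicircle law when $\beta\neq0$.
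\end{proof}

\end{document}
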